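\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{claim}{}[section]
\newtheorem{theorem}[claim]{Theorem}
\newtheorem{lemma}[claim]{Lemma}
\newtheorem{proposition}[claim]{Proposition}
\newtheorem{corollary}[claim]{Corollary}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vt}{\mathbin{\bar\otimes}}

\begin{document}
\title[Iterated injective envelopes]{Iterated Injective Envelopes, \\
Weak$^{*}$ Continuity, and Non-exact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A von Neumann algebra sits in a canonical corner of the second dual of its
injective envelope. We show that if this construction is repeated infinitely
often, the result is always an injective von Neumann algebra, and that no
finite number of repetitions suffices. Indeed for each $m$ there is a chain of
$m$ inclusions of von Neumann algebras, each of which factors through $B(H)$,
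whose composition cannot be approximately factored through matrix algebras. The
case $m=1$ is equivalent to the existence of a von Neumann algebra which is not
weakly exact. The proof rests on a short, elementary construction of residually
finite non-exact groups, which uses no small cancellation theory.
\end{abstract}
\maketitle

\section{Introduction}
\label{Int}

A recurring theme in the theory of operator algebras is that weak$^{*}$
continuity need not be assumed, because it is forced by the matrix norms.
Blecher, Effros and Zarikian \cite{BEZ} proved this for the adjointable
multipliers of a dual operator space, and hence for $C^{*}$-algebraic module
actions. Connes' theorem \cite{Connes} is an approximate result of the same
kind. It states that if the identity mapping of a von Neumann algebra factors
through $B(H)$ by arbitrary unital completely positive mappings, then it is a
limit of weak$^{*}$ continuous factorizations through matrix algebras (see
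\cite{EOR} for the operator space version).

In \cite{BEZ}, \S 4, an operator space $X$ is brought into the von Neumann
algebra setting by passing to its injective envelope $I(X)$, and then to
$I(X)^{**}$. Each of these steps may destroy what the other achieves: $I(X)$ is
injective but need not be a dual space, whereas $I(X)^{**}$ is a dual space but
need not be injective. It is natural to ask how often the process must be
repeated in order to obtain both properties, without disturbing the weak$^{*}$
topology that one started with. In this paper we answer that question for von
Neumann algebras.

To be precise, we write \emph{u.c.p.} for unital completely positive, and
\emph{normal} for weak$^{*}$ continuous. All inclusions of von Neumann algebras
are normal and unital. Let $M\subseteq B(H)$ and $N$ be von Neumann algebras,
and let $\varphi:M\to N$ be a normal u.c.p. mapping. We say that $\varphi$ is
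\emph{extendible} if it has a u.c.p. extension $B(H)\to N$, which is not
required to be normal. We say that $\varphi$ is \emph{semidiscrete} (or weakly
nuclear) if it is a point-weak$^{*}$ limit of compositions
\[
M\stackrel{\alpha}{\longrightarrow}\mathbb M_{n}
\stackrel{\beta}{\longrightarrow}N
\]
of completely positive contractions, where $\mathbb M_{n}$ denotes the
$n\times n$ matrices. Semidiscrete mappings are extendible, and Connes' theorem
is the converse for identity mappings.

Hamana's injective envelope $I(M)$ is an injective $C^{*}$-algebra containing
$M$ as a unital $C^{*}$-subalgebra \cite{Hamana}. Let $z_{M}$ be the central
projection in $M^{**}\subseteq I(M)^{**}$ which supports the canonical
surjection $M^{**}\to M$. We define
\[
M^{+}=z_{M}\,I(M)^{**}z_{M},
\]
and we identify $M$ with the von Neumann subalgebra $z_{M}M$ of $M^{+}$. This
is the universal extendible inclusion of $M$ (Lemma \ref{universal}). Letting
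$M^{(0)}=M$ and $M^{(j+1)}=(M^{(j)})^{+}$, we obtain a tower
\[
M\subseteq M^{(1)}\subseteq M^{(2)}\subseteq\cdots\subseteq M^{(\omega)}.
\]
Here $M^{(\omega)}$ is the von Neumann algebra generated by the union, in the
sum of the representations which are normal on every $M^{(j)}$.

\begin{theorem}
\label{main}
\begin{itemize}
\item[(a)] For any von Neumann algebra $M$, the von Neumann algebra
$M^{(\omega)}$ is injective.
\item[(b)] For each $m\geq1$ there is a residually finite group $\Gamma_{m}$,
generated by $3^{m+1}$ involutions, and a chain of von Neumann algebras with
separable preduals
\[
L(\Gamma_{m})=M_{0}\subseteq M_{1}\subseteq\cdots\subseteq M_{m},
\]
such that each inclusion $M_{i-1}\subseteq M_{i}$ is extendible, but the
inclusion $M_{0}\subseteq M_{m}$ is not semidiscrete.
\item[(c)] There is a $\mathrm{II}_{1}$ factor $M$ with separable predual for
which none of the inclusions $M\subseteq M^{(m)}$, $m<\infty$, is semidiscrete.
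In particular no injective von Neumann algebra lies between $M$ and $M^{(m)}$.
\end{itemize}
\end{theorem}

Part (a) is proved in \S\ref{envelopes}. It is a fairly soft consequence of a
known martingale convergence theorem, and the substance of the paper is (b). The
groups are constructed in \S\ref{walls}, as limits of explicit finite
$2$-groups, and the chains are constructed in \S\ref{chains}. In
\S\ref{applications} we deduce (c), and we show that the compositions of $m$
extendible mappings form a strictly decreasing sequence of classes. In
\S\ref{examples} we relate the results to exactness, and we indicate what
remains open.

The first level of the tower has been well studied, in a different language.
Ding and Peterson (\cite{DP}, Theorem 5.8) showed that all extendible inclusions
of $M$ are semidiscrete if and only if $M$ is weakly exact in the sense of
Kirchberg. Ozawa \cite{Ozawa} had shown that $L(\Gamma)$ is weakly exact if and
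only if $\Gamma$ is exact. Thus, apart from the number of generators, the case
$m=1$ of (b) is known. It follows from the existence of non-exact groups, due to
Gromov \cite{Gromov} (see also \cite{AD,Osajda2}), and of residually finite
ones, due to Osajda \cite{Osajda1}. Those constructions use graphical small
cancellation theory. To our knowledge the cases $m\geq2$ are new, as is the
proof for $m=1$.

Several of our tools have antecedents in that literature. Willett
\cite{Willett} showed that finite graphs of large girth obstruct exactness. The
use of walls and $\mathbb Z/2$-covers in this context comes from
\cite{AGS,AO,Osajda2}. The idea of assigning partially commuting generators to
walls is due to Haglund and Wise \cite{HW}, and we use the corresponding Magnus
expansion (cf. \cite{DK}). The limits in \S\ref{chains} are of the type
introduced by Benjamini and Schramm \cite{BS}. For the role of equivariant
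mappings on $\ell^{\infty}(\Gamma)$ see \cite{BEW}.

\section{Some von Neumann algebra preliminaries}
\label{prelim}

Our general reference is \cite{BO}, where Connes' theorem may be found for
arbitrary von Neumann algebras. By Arveson's extension theorem, a normal u.c.p.
mapping is extendible if and only if it factors by u.c.p. mappings through some
injective operator system. Hence the notion does not depend upon the
representation. Both extendibility and semidiscreteness are preserved by
composition, on either side, with normal u.c.p. mappings.

Suppose that a von Neumann algebra $M$ is a unital $C^{*}$-subalgebra of a
$C^{*}$-algebra $A$. Let $\theta:A\to N$ be a u.c.p. mapping into a von Neumann
algebra, with normal extension $\tilde\theta:A^{**}\to N$. Then
\begin{equation}
\label{normalpart}
\theta|_{M}\ \mbox{is normal}\quad\Longleftrightarrow\quad
\tilde\theta(z_{M})=1,
\end{equation}
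and in this case $\tilde\theta(a)=\tilde\theta(z_{M}az_{M})$ for all
$a\in A^{**}$. Indeed if $\theta|_{M}$ is normal, then $\tilde\theta|_{M^{**}}$
factors through the surjection $M^{**}\to M$. Conversely if
$\tilde\theta(z_{M})=1$, then $z_{M}$ is in the multiplicative domain of
$\tilde\theta$, and $x\mapsto z_{M}x$ is normal on $M$.

We will need to tensor mappings which are not normal. The following is standard.

\begin{lemma}
\label{tensor}
Let $N,A,B$ be von Neumann algebras, and let $\Phi:A\to B$ be u.c.p. Then there
is a unique u.c.p. mapping $\id\otimes\Phi:N\vt A\to N\vt B$ such that
\[
(f\otimes\id)\circ(\id\otimes\Phi)=\Phi\circ(f\otimes\id)\qquad(f\in N_{*}).
\]
If a group acts on the three algebras and $\Phi$ is equivariant, then so is
$\id\otimes\Phi$.
\end{lemma}

\proof
Represent $N$ on a Hilbert space $K$, regard the elements of $B(K)\vt A$ as
matrices over $A$, and apply $\Phi$ to each entry. This is a u.c.p. mapping into
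$B(K)\vt B$. The formula holds when $f$ is a matrix coefficient, and hence by
norm continuity for all $f\in B(K)_{*}$. It follows from the formula that the
image of $N\vt A$ commutes with $N'\otimes1$, and thus lies in $N\vt B$.
Uniqueness and equivariance also follow from the formula.
\endproof

The next result is the martingale convergence theorem \cite{HT} for the
generalized conditional expectations of Accardi and Cecchini \cite{AC}. We
recall the short argument.

\begin{lemma}
\label{martingale}
Let $N$ be a von Neumann algebra with a faithful normal state, generated by von
Neumann subalgebras $N_{0}\subseteq N_{1}\subseteq\cdots$. Then there are u.c.p.
mappings $E_{j}:N\to N_{j}$ with $E_{j}(x)\to x$ $\sigma$-strongly for each
$x\in N$.
\end{lemma}

\proof
Represent $N$ with a cyclic and separating vector $\xi$, and let $J$ be the
modular conjugation. Let $J_{j}$ be the modular conjugation of $N_{j}$ on
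$H_{j}=\overline{N_{j}\xi}$, extended by zero on $H_{j}^{\perp}$. Since $JxJ$
commutes with $N_{j}$, there is a unique $E_{j}(x)\in N_{j}$ which agrees with
$J_{j}JxJJ_{j}$ on $H_{j}$. The mapping $E_{j}$ is u.c.p.

Let $D_{j}$ be the difference of the real orthogonal projections onto the
closures of $(N_{j})_{sa}\xi$ and $i(N_{j})_{sa}\xi$, and define $D$ in the same
way for $N$. By \cite{RvD}, we have polar decompositions $D_{j}=J_{j}|D_{j}|$
and $D=J|D|$, and $|D|$ has dense range. Since $D_{j}\to D$ strongly, we have
$|D_{j}|\to|D|$, and therefore $J_{j}\to J$ strongly. Thus
$E_{j}(x)\xi=J_{j}Jx\xi\to x\xi$, which suffices because $\xi$ is separating.
\endproof

\section{Iterated envelopes}
\label{envelopes}

The inclusion $M\subseteq M^{+}$ is extendible, since it is the restriction of
the u.c.p. mapping $a\mapsto z_{M}az_{M}$ on $I(M)$. We let $\mathcal E_{m}$
denote the class of compositions of $m$ extendible mappings. Thus
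$\mathcal E_{m+1}\subseteq\mathcal E_{m}$, and the inclusion
$M\subseteq M^{(m)}$ is in $\mathcal E_{m}$.

\begin{lemma}
\label{universal}
Any mapping $\varphi:M\to N$ in $\mathcal E_{m}$ has a normal u.c.p. extension
$M^{(m)}\to N$.
\end{lemma}

\proof
If $m=1$, then $\varphi$ has a u.c.p. extension $\theta:I(M)\to N$. By
(\ref{normalpart}), the restriction of $\tilde\theta$ to $M^{+}$ is the desired
mapping. In general write $\varphi=\varphi''\circ\varphi'$, where
$\varphi'\in\mathcal E_{m-1}$ and $\varphi''$ is extendible. By induction
$\varphi'$ has a normal u.c.p. extension $\psi$ to $M^{(m-1)}$, and we apply the
first case to the extendible mapping $\varphi''\circ\psi$.
\endproof

Let $A$ be the $C^{*}$-algebraic inductive limit of the $M^{(j)}$, and put
$z_{j}=z_{M^{(j)}}\in A^{**}$. A state which is normal on $M^{(j+1)}$ is normal
on $M^{(j)}$, and so $z_{j+1}\leq z_{j}$ by (\ref{normalpart}). The infimum
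$z_{\omega}$ of these projections commutes with each $M^{(j)}$, and is therefore
central. We have
\[
M^{(\omega)}=z_{\omega}A^{**}.
\]
The homomorphism $x\mapsto z_{\omega}x$ is normal on $M^{(j)}$ since
$z_{\omega}\leq z_{j}$. It is faithful since a normal state of $M^{(j)}$ may be
successively extended to normal states of the later algebras. The inclusions
$M^{(j)}\subseteq M^{(\omega)}$ are extendible, and thus Theorem \ref{main}(a)
is a special case of the following.

\begin{theorem}
\label{infinite}
Suppose that a von Neumann algebra $M\subseteq B(H)$ is generated by von Neumann
subalgebras $M_{0}\subseteq M_{1}\subseteq\cdots$, and that each inclusion
$M_{j}\subseteq M$ is extendible. Then $M$ is injective.
\end{theorem}

\proof
Let $\theta_{j}:B(H)\to M$ be a u.c.p. mapping which fixes $M_{j}$. Fix a finite
set $\mathcal F\subseteq M_{sa}$ and finitely many vectors in $H$. There is a
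separable closed subspace $K$ containing these vectors, and a countable set
$\mathcal D\subseteq\bigcup_{j}(M_{j})_{sa}$, such that $K$ is invariant under
$\mathcal D\cup\mathcal F$, and $\mathcal F|_{K}$ lies in the von Neumann
algebra $N\subseteq B(K)$ generated by $\mathcal D|_{K}$. To see this we
alternate two operations countably often. First we enlarge $\mathcal D$, using
the Kaplansky density theorem, so that each $x\in\mathcal F$ is approximated
strongly on the current subspace by elements of $\mathcal D$ of norm at most
$\|x\|$. Then we enlarge the subspace so as to make it invariant.

Let $N_{j}\subseteq M_{j}$ be the von Neumann algebra generated by
$\mathcal D\cap M_{j}$. The restriction $N_{j}\to N_{j}|_{K}$ is a normal
surjection, and so it has a $*$-homomorphic right inverse $s_{j}$. Let
$E_{j}:N\to N_{j}|_{K}$ be as in Lemma \ref{martingale}, and extend
$s_{j}\circ E_{j}$ to a completely positive contraction
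$\psi_{j}:B(K)\to B(H)$. Define
\[
\Theta_{j}:B(H)\to M:x\mapsto\theta_{j}\bigl(\psi_{j}(P_{K}x|_{K})\bigr).
\]
For $x\in\mathcal F$ and $\eta\in K$ we have
$\Theta_{j}(x)\eta=E_{j}(x|_{K})\eta\to x\eta$. Letting $\mathcal F$ and the
vectors vary, we obtain a net of completely positive contractions $B(H)\to M$
which converges to the identity on $M$. Any point-weak$^{*}$ cluster point is a
completely positive projection onto $M$.
\endproof

\section{Walls and keys}
\label{walls}

In this section $m\geq1$ is fixed. We construct a group whose Cayley graph has
$m$ families of partitions into finite subgraphs. It will turn out that the
common refinement of $m$ random partitions, one from each family, is locally
close to a trivalent tree.

Let $T=\{1,2,3\}$ and $S=T\times T^{m}$. If $\sigma=(s,w)\in S$, we call $s$ the
\emph{direction} and $w=(w_{1},\dots,w_{m})$ the \emph{label} of $\sigma$. Let
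$F$ be the group generated by $S$ subject to the relations $\sigma^{2}=e$, and
let $G$ be a quotient of $F$. A \emph{step} in $G$ is a pair
$(g,\sigma)\in G\times S$. It leads from $g$ to $g\sigma$, and its
\emph{reverse} is $(g\sigma,\sigma)$. A \emph{path} is a finite, possibly empty,
sequence of consecutive steps. It is determined by its initial point and a word
in $S$.

A \emph{wall system} consists of a finite quotient $G$ of $F$, a finite $G$-set
$W$ of \emph{walls}, and an equivariant mapping $a:G\times T\to W$ such that
\[
a(g\sigma,s)=a(g,s)\quad\mbox{whenever $\sigma$ has direction $s$}.
\]
We say that the step $(g,(s,w))$ \emph{crosses} the wall $a(g,s)$, and that it
has the \emph{colour} $(a(g,s),w)$. A step and its reverse have the same colour.
A \emph{key of type $i$} on $W$, where $1\leq i\leq m$, is a pair $(i,f)$ with
$f:W\to T$ a function. A step of colour $(b,w)$ \emph{obeys} this key if
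$w_{i}=f(b)$, and a path obeys the key if all of its steps do. The group $G$
permutes the keys of each type. These notions are transferred in the obvious way
to any quotient of $F$ which maps onto $G$.

We will construct wall systems $(G_{k},W_{k},a_{k})$, $k\geq0$, with compatible
mappings $G_{k+1}\to G_{k}$ and $W_{k+1}\to W_{k}$. Thus a key on $W_{k}$ may be
regarded as a key on $W_{k+1}$. As soon as $W_{j}$ has been constructed, we fix
an integer $t_{j}\geq1$ with
\begin{equation}
\label{tj}
2m\,3^{|W_{j}|}\,(2/3)^{t_{j}}\leq2^{-j}/100 .
\end{equation}
We use the following terminology.
\begin{itemize}
\item A word is \emph{$j$-flat} if its path obeys some key on $W_{j}$. By
equivariance this does not depend upon the initial point.
\item A word, or a path, is \emph{$k$-good} if consecutive directions in it are
distinct, and for each $j<k$ it has no $j$-flat segment of length $t_{j}+1$. It
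is \emph{good} if it is $k$-good for all $k$.
\item The \emph{old keys} at stage $k$ are the keys on $W_{k-1}$. There are none
at stage $0$.
\item Two walls in $W_{k}$ are \emph{adjacent} if they are equal, or if they
have the form $a_{k}(g,s)$ and $a_{k}(g',s')$, where $g$ and $g'$ are joined by
a path obeying an old key. This relation is symmetric and $G_{k}$-invariant.
\end{itemize}
Flatness and goodness pass to segments.

\begin{proposition}
\label{tower}
There are wall systems as above, in which each $G_{k}$ is a finite $2$-group,
and integers $\ell_{0}<\ell_{1}<\cdots$, with the following properties at each
stage $k$.
\begin{itemize}
\item[(i)] Given any two walls, each $k$-good path of length $\ell_{k}$ crosses
a wall which is adjacent to neither of them.
\item[(ii)] A $k$-good path of length at most $\ell_{k}+1$ crosses no wall
twice.
\item[(iii)] If $k\geq1$, a closed path in $G_{k}$ uses each colour an even
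number of times.
\item[(iv)] A closed path in $G_{k}$ which obeys an old key lifts to a closed
path in $G_{k+1}$.
\end{itemize}
\end{proposition}

\proof
Let $G_{0}=(\mathbb Z/2)^{S}$, and let $P_{s}$ be the subgroup generated by the
elements of $S$ with direction $s$. We put $W_{0}=\coprod_{s}G_{0}/P_{s}$,
$a_{0}(g,s)=gP_{s}$, and $\ell_{0}=3$. Suppose that two steps of a $0$-good path
of length at most $4$ have the same direction $s$. Then they are separated by
one or two steps, whose directions differ from $s$ and from each other. Hence
they cross different walls. This proves (ii), and (i) follows since adjacency at
stage $0$ is equality.

Now suppose that $(G,W,a)=(G_{k},W_{k},a_{k})$ and $\ell=\ell_{k}$ satisfy
(i)--(iii). We construct the next stage, and verify (iv) for $k$ and (i)--(iii)
for $k+1$. From (i) and (ii) we have:
\begin{itemize}
\item[$(*)$] if two steps of a $k$-good path cross the same wall $b\in W$, then
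some step between them crosses a wall which is not adjacent to $b$.
\end{itemize}
Put
\[
t=\max\{\ell,\,t_{k}+1\},\quad d=t+2\ell+1,\quad n=5d+1,\quad
\ell_{k+1}=2n+1 .
\]
Unless otherwise stated, walls, colours and old keys will refer to stage $k$.

\smallskip
\emph{An intermediate group.} Call two finite sequences of colours equivalent if
one is obtained from the other by repeatedly interchanging neighbouring terms
whose walls are adjacent. The classes form a monoid under concatenation. Call a
class \emph{null} if it has length greater than $\ell_{k+1}$, or if it has a
representative with two equal neighbouring terms. The null classes span an ideal
in the monoid algebra over $\mathbb F_{2}$. The quotient $R$ is a finite algebra
with the non-null classes as a basis, and $G$ acts on it by automorphisms. Let
$x_{c}\in R$ be the class of the colour $c$. Then $(1+x_{c})^{2}=1$, and the
elements of $R$ with constant term $1$ form a finite $2$-group $U$.

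Let $G'$ be the subgroup of $U\rtimes G$ generated by the elements
\[
\bigl(1+x_{(a(e,s),w)},\,\sigma\bigr),\qquad\sigma=(s,w)\in S .
\]
These have square $e$, because $\sigma$ fixes the wall $a(e,s)$. Thus $G'$ is a
quotient of $F$ which maps onto $G$, and it is a finite $2$-group. For a path
$\gamma$ with successive colours $c_{1},\dots,c_{r}$, we let
\[
\chi(\gamma)=(1+x_{c_{1}})\cdots(1+x_{c_{r}}).
\]
Two paths in $G'$ with the same initial point have the same end point if and
only if this is true in $G$ and they have the same value of $\chi$.

We claim the following.
\begin{itemize}
\item[$(**)$] Let $\gamma$ be a $k$-good path in $G'$ of length
$r\leq\ell_{k+1}$, with the same initial and end points as a concatenation of
paths $\pi_{1}\cdots\pi_{h}$. Then there is a function
$q:\{1,\dots,r\}\to\{1,\dots,h\}$ such that the colour of the $p$-th step of
$\gamma$ occurs in $\pi_{q(p)}$, and $q(p)\leq q(p')$ whenever $p'-p>\ell$.
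\end{itemize}
Indeed the interchanges never alter the order of two terms whose walls are not
adjacent. Hence by $(*)$, the class of the colour sequence of $\gamma$ is not
null. It occurs with coefficient $1$ in $\chi(\gamma)$, since all of the other
terms are shorter. Therefore it occurs in the expansion of
$\chi(\pi_{1})\cdots\chi(\pi_{h})$. This means that the colour sequence of
$\gamma$ can be rearranged by interchanges into a sequence $y_{1}\cdots y_{h}$,
where $y_{j}$ consists of colours of $\pi_{j}$. Let $q(p)$ be the index of the
factor into which the $p$-th term is moved. If $p'-p>\ell$, then by (i) some
step between the steps $p$ and $p'$ crosses a wall adjacent to neither of their
walls. The order of these three terms is preserved, and so $q(p)\leq q(p')$.

\smallskip
\emph{The next stage.} Let $W_{k+1}$ be the quotient of $G'\times T$ by the
equivalence relation generated by the following identifications:
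\begin{itemize}
\item $(g,s)\sim(g\sigma,s)$ if $\sigma$ has direction $s$;
\item $(g,s)\sim(g',s')$ if $a(g,s)=a(g',s')$, and $g$ and $g'$ are joined in
$G'$ by a path obeying an old key.
\end{itemize}
This relation is $G'$-invariant, and equivalent pairs have the same wall in $W$.
Thus we have a wall system on $G'$, whose walls and colours we call \emph{new}.
It is immediate from the definition of adjacency that
\begin{itemize}
\item[$({*}{*}{*})$] if $(g,s)$ and $(g',s')$ determine the same new wall, lying
over $b\in W$, then $g$ and $g'$ are joined in $G'$ by a path all of whose walls
are adjacent to $b$.
\end{itemize}

Let $V$ be the $\mathbb F_{2}$-vector space with the new colours as a basis. We
let $G_{k+1}$ be the subgroup of $V\rtimes G'$ generated by the involutions
$(c_{\sigma},\sigma)$, where $c_{\sigma}$ is the new colour of the step
$(e,\sigma)$. We pull the new wall system back to $G_{k+1}$. This group is a
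finite $2$-group, and a path in it is closed if and only if it is closed in $G'$
and uses each new colour an even number of times. In particular (iii) holds at
stage $k+1$.

\smallskip
\emph{Proof of} (iv). Let $\gamma$ be a closed path in $G$ obeying an old key,
so that $k\geq1$. Its walls are pairwise adjacent, and thus the factors of
$\chi(\gamma)$ commute. By (iii) we have $\chi(\gamma)=1$, and so $\gamma$ lifts
to a closed path in $G'$. Owing to the second identification, two steps of the
lift have the same new colour if and only if they have the same colour. Hence
each new colour is used an even number of times, and $\gamma$ lifts to a closed
path in $G_{k+1}$.

\smallskip
\emph{Proof of} (ii). Suppose that a $(k+1)$-good path of length at most
$\ell_{k+1}+1$ crosses a new wall twice, and let $b$ be the image of that wall
in $W$. Let $\gamma$ be the segment strictly between the two crossings. By
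$({*}{*}{*})$, and $(**)$ with $h=1$, all of the walls crossed by $\gamma$ are
adjacent to $b$. This contradicts $(*)$.

\smallskip
\emph{Proof of} (i). Suppose that every new wall crossed by some $(k+1)$-good
path of length $2n+1$ is adjacent, at stage $k+1$, to one of two given new
walls. Two of the steps numbered $1$, $n+1$, $2n+1$ cross new walls $b_{1}'$ and
$b_{2}'$ which are adjacent to the same new wall $b'$. Let $\gamma$ be the
segment joining the initial points of these two steps. It has length $n$ or
$2n$.

We may also join these two points in $G'$ by travelling along $b_{1}'$, then to
$b'$, along $b'$, then to $b_{2}'$, and along $b_{2}'$. By $({*}{*}{*})$ and the
definition of adjacency at stage $k+1$, this gives a concatenation
$\pi_{1}\cdots\pi_{5}$ of possibly empty paths with the following properties.
Each of $\pi_{1},\pi_{3},\pi_{5}$ crosses only walls adjacent to a single wall
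of $W$, and each of $\pi_{2},\pi_{4}$ obeys a key on $W$.

Let $q$ be given by $(**)$. We have
\[
1\leq q(1)\leq q(1+d)\leq\cdots\leq q(1+5d)\leq5,
\]
and so $q(p_{0})=q(p_{0}+d)$ for some $p_{0}$. It follows that $q$ has this same
value on the $t$ consecutive integers $p$ with $p_{0}+\ell<p<p_{0}+d-\ell$. Thus
$\gamma$ has a segment of length $t$ all of whose colours occur in one path
$\pi_{j}$. If $j$ is odd this contradicts (i) at stage $k$, since $t\geq\ell$.
If $j$ is even the segment is $k$-flat, which is impossible since $t>t_{k}$ and
$\gamma$ is $(k+1)$-good.
\endproof

We let $\Gamma=\Gamma_{m}$ be the image of $F$ in $\prod_{k}G_{k}$. It is
residually a finite $2$-group.

\begin{corollary}
\label{group}
\begin{itemize}
\item[(a)] A non-empty good word is not trivial in $\Gamma$. For all large $k$,
its path crosses no wall of $W_{k}$ twice.
\item[(b)] For any key on $W_{k}$, the steps in $\Gamma$ which obey it form a
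graph whose connected components are finite.
\end{itemize}
\end{corollary}

\proof
The second assertion in (a) follows from (ii), and then the first follows from
(iii). A key on $W_{k}$ is old at every stage after $k$. By (iv), a path which
obeys it and is closed in $G_{k+1}$ is closed in each later group, and hence in
$\Gamma$. Thus each component is mapped injectively into $G_{k+1}$.
\endproof

\section{Finite chains}
\label{chains}

We now prove Theorem \ref{main}(b). Let $\Omega$ be the locally compact
metrizable space of non-empty subsets of $\Gamma\times S$, with the product
topology and the left translation action of $\Gamma$. The \emph{vertices} of
$B\in\Omega$ are the initial points of its steps. The sets
\[
\Omega_{g}=\{B\in\Omega:g\mbox{ is a vertex of }B\}\qquad(g\in\Gamma)
\]
are compact and open, and they cover $\Omega$.

A \emph{block} of a key is the set of steps in one of the components in
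Corollary \ref{group}(b). Each $g\in\Gamma$ is a vertex of exactly one block of
a given key. We let $\nu_{i,k}$ be the average, over all keys of type $i$ on
$W_{k}$, of the counting measure on the set of blocks of the key. This is a
$\Gamma$-invariant measure on $\Omega$ with $\nu_{i,k}(\Omega_{g})=1$. We fix a
free ultrafilter, and let $\nu_{i}$ be the invariant Radon measure defined by
\[
\int h\,d\nu_{i}=\lim_{k}\int h\,d\nu_{i,k}\qquad(h\in C_{c}(\Omega)).
\]

\begin{lemma}
\label{mean}
There is an equivariant u.c.p. mapping
$\Phi_{i}:\ell^{\infty}(\Gamma)\to L^{\infty}(\Omega,\nu_{i})$.
\end{lemma}

\proof
If $f\in\ell^{\infty}(\Gamma)$ and $B$ is a block, let $\bar f(B)$ be the
average of $f$ over the finitely many vertices of $B$. The functional
\[
h\mapsto\lim_{k}\int h\bar f\,d\nu_{i,k}
\]
on $C_{c}(\Omega)$ is bounded by $\|f\|_{\infty}\int|h|\,d\nu_{i}$, and hence is
given by an element $\Phi_{i}(f)$ of $L^{\infty}(\Omega,\nu_{i})$. The mapping
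$\Phi_{i}$ is linear, unital, positive and equivariant. It is completely
positive since the algebras are commutative.
\endproof

For $0\leq i\leq m$ we give $\Omega^{i}$ the measure
$\nu_{1}\times\cdots\times\nu_{i}$ and the diagonal action. Letting $\lambda$ be
the left regular representation, we define
\[
M_{i}=\{x\in L^{\infty}(\Omega^{i})\vt B(\ell^{2}\Gamma):
x(gz)=\lambda_{g}x(z)\lambda_{g}^{*}\ \mbox{a.e., for all }g\in\Gamma\}.
\]
This is a standard realization of the crossed product
$L^{\infty}(\Omega^{i})\rtimes\Gamma$. The coordinate projections give
inclusions $M_{0}\subseteq\cdots\subseteq M_{m}$. The algebra
$M_{0}=\lambda(\Gamma)'\cong L(\Gamma)$ is generated by the unitaries
$\rho_{\sigma}:\delta_{g}\mapsto\delta_{g\sigma}$.

\begin{lemma}
\label{steps}
Each inclusion $M_{i-1}\subseteq M_{i}$ is extendible.
\end{lemma}

\proof
The algebra $N=L^{\infty}(\Omega^{i-1})\vt B(\ell^{2}\Gamma)$ is injective, and
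it carries an action of $\Gamma$ whose fixed point algebra is $M_{i-1}$. The
fixed point algebra of the diagonal action on
$N\vt L^{\infty}(\Omega,\nu_{i})$ is $M_{i}$. The unital $*$-homomorphism
\[
\pi:N\to N\vt\ell^{\infty}(\Gamma):x\mapsto(g\cdot x)_{g\in\Gamma}
\]
takes its values in the fixed points of the diagonal action. Hence by Lemmas
\ref{tensor} and \ref{mean}, $(\id\otimes\Phi_{i})\circ\pi$ is a u.c.p. mapping
of $N$ into $M_{i}$. It sends $x\in M_{i-1}$ to $x\otimes1$.
\endproof

Let $\mu=\nu_{1}\times\cdots\times\nu_{m}$. For
$z=(B_{1},\dots,B_{m})\in\Omega^{m}$, let $V(z)$ be the set of common vertices
of the $B_{i}$, and let $D(z)=B_{1}\cap\cdots\cap B_{m}$. We have
$\mu\{z:e\in V(z)\}=1$. We say that $g\in V(z)$ is \emph{exceptional} if for
some $j$ it is the initial point of a good $j$-flat path of length $t_{j}$ in
$D(z)$. Let $D_{0}(z)$ consist of the steps in $D(z)$ neither of whose end
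points is exceptional.

\begin{lemma}
\label{forest}
For almost every $z$, the set $D_{0}(z)$ consists of the oriented edges of a
forest in which all degrees are at most $3$. If $\deg_{z}(e)$ is the number of
steps in $D_{0}(z)$ which start at $e$, then
\[
\int\deg_{z}(e)\,d\mu(z)\geq2.88 .
\]
\end{lemma}

\proof
Let $\mu_{k}=\nu_{1,k}\times\cdots\times\nu_{m,k}$. Then
$\mu_{k}(C)\to\mu(C)$ along the ultrafilter for each compact open set $C$. If
each $B_{i}$ is a block of a key of type $i$, then $D(z)$ is closed under
reversal. Moreover at each $g\in V(z)$ it has exactly one step in each
direction, since the $i$-th key prescribes the $i$-th coordinate of the label.
The set on which either statement fails is a countable union of compact open
sets, which are null for every $\mu_{k}$. Thus both statements hold
$\mu$-almost everywhere.

The restriction of $\mu_{k}$ to $\{z:e\in V(z)\}$ is the joint distribution of
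the blocks through $e$ of $m$ independent, uniformly distributed keys, one of
each type. Consider a good word of length $t\geq1$. For large $k$ its path from
$e$ crosses $t$ distinct walls of $W_{k}$, and so it obeys all $m$ keys with
probability $3^{-mt}$. Hence the set of $z$ for which this path lies in $D(z)$
has $\mu$-measure $3^{-mt}$.

A good $j$-flat word of length $t$ is determined by its directions, by a key on
$W_{j}$ which its path from $e$ obeys, and by the coordinates of the labels
which that key does not prescribe. The number of such words is therefore at most
\[
3\cdot2^{t-1}\cdot m\,3^{|W_{j}|}\cdot3^{(m-1)t}.
\]
It follows from (\ref{tj}) that
\[
\mu\{z:e\mbox{ is exceptional}\}
\leq\sum_{j\geq0}2m\,3^{|W_{j}|}(2/3)^{t_{j}}\leq\frac1{50}.
\]
By the invariance of $\mu$ and reversal, the integrated number of steps of
$D(z)$ from $e$ with exceptional end point equals the integrated number with
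exceptional initial point. Each is at most $3/50$, and thus
$\int\deg_{z}(e)\,d\mu\geq3-6/50=2.88$.

Since there is at most one step in each direction at each vertex, a path in
$D_{0}(z)$ without backtracking has distinct consecutive directions. We claim
that it is good. If not, a shortest segment which is not good is $j$-flat of
length $t_{j}+1$ for some $j$. Deleting its last step, we see that its initial
point is exceptional, a contradiction. By Corollary \ref{group}(a), no non-empty
path of this kind is closed, and so the graph is a forest.
\endproof

The following completes the proof of Theorem \ref{main}(b).

\begin{theorem}
\label{notsemi}
There is no net of completely positive contractions
$\alpha_{\iota}:M_{0}\to\mathbb M_{n(\iota)}$ and
$\beta_{\iota}:\mathbb M_{n(\iota)}\to M_{m}$ such that
$\beta_{\iota}\alpha_{\iota}(\rho_{\sigma})\to\rho_{\sigma}$ in the weak$^{*}$
topology for all $\sigma\in S$.
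\end{theorem}

\proof
The formula
\[
\Tr(x)=\int\langle x(z)\delta_{e},\delta_{e}\rangle\,d\mu(z)
\]
defines a normal weight on $M_{m}$. It is a trace, since $\mu$ is invariant and
the matrix entries of $x\in M_{m}$ satisfy
$x(z)_{g,e}=x(g^{-1}z)_{e,g^{-1}}$. Let $p(z)$ be the projection onto
$\ell^{2}(V(z))$. Then $p\in M_{m}$, and $\Tr$ restricts to a normal tracial
state on $N=pM_{m}p$. We define $u_{\sigma}\in N$ by
\[
u_{\sigma}(z)\delta_{g}=
\begin{cases}
\delta_{g\sigma}&\mbox{if }(g,\sigma)\in D_{0}(z),\\
0&\mbox{otherwise.}
\end{cases}
\]
By Lemma \ref{forest},
\begin{equation}
\label{lower}
\sum_{\sigma\in S}\Tr(p\rho_{\sigma}p\,u_{\sigma})
=\int\deg_{z}(e)\,d\mu(z)\geq2.88 .
\end{equation}

On the other hand, $\sum_{\sigma}u_{\sigma}(z)$ is the adjacency operator of a
forest with degrees at most $3$. Its norm is at most $2\sqrt2$, the norm for the
trivalent tree. For each $h\in\Gamma$, the operator
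$\sum_{\sigma}\rho_{\sigma}\otimes u_{\sigma}(z)$ preserves the closed span of
$\{\delta_{hg}\otimes\delta_{g}:g\in\Gamma\}$, and acts there as a copy of this
adjacency operator. Hence
\begin{equation}
\label{upper}
\Bigl\|\sum_{\sigma\in S}\rho_{\sigma}\otimes u_{\sigma}
\Bigr\|_{M_{0}\otimes_{\min}N}\leq2\sqrt2 .
\end{equation}

Pointwise transposition $b\mapsto b^{\mathrm t}$ is a $*$-antiautomorphism of
$N$ which fixes each $u_{\sigma}$. Given completely positive contractions
$\alpha:M_{0}\to\mathbb M_{n}$ and $\beta:\mathbb M_{n}\to M_{m}$, we define a
linear functional on $\mathbb M_{n}\otimes N$ by
\[
f(y\otimes b)=\Tr(p\beta(y)p\,b^{\mathrm t}).
\]
It is positive, since for $v=\sum_{j}y_{j}\otimes b_{j}$ we have
\[
f(v^{*}v)=\sum_{j,l}\Tr\bigl((b_{j}^{\mathrm t})^{*}\,
\beta(y_{j}^{*}y_{l})\,b_{l}^{\mathrm t}\bigr)\geq0 .
\]
Thus $\|f\|=f(1)\leq1$. Applying $f\circ(\alpha\otimes\id)$ to the tensor in
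(\ref{upper}), we obtain
\[
\Bigl|\sum_{\sigma\in S}\Tr\bigl(p\,\beta\alpha(\rho_{\sigma})\,p\,
u_{\sigma}\bigr)\Bigr|\leq2\sqrt2<2.83 .
\]
The functionals $x\mapsto\Tr(pxp\,u_{\sigma})$ are normal on $M_{m}$, and so a
net as in the statement would contradict (\ref{lower}).
\endproof

\section{Some applications}
\label{applications}

We begin with the remaining part of Theorem \ref{main}.

\begin{corollary}
\label{factor}
Suppose that $M$ contains $L(\Gamma_{m})$ as the range of a normal conditional
expectation. Then the inclusion $M\subseteq M^{(m)}$ is not semidiscrete. This
applies for all $m$ at once to the $\mathrm{II}_{1}$ factor
$L(\Gamma_{1}*\Gamma_{2}*\cdots)$, and to any free ultrapower of the hyperfinite
$\mathrm{II}_{1}$ factor.
\end{corollary}

\proof
Let $M_{0}\subseteq\cdots\subseteq M_{m}$ be the chain of \S\ref{chains}. The
conditional expectation $M\to M_{0}$, followed by the inclusion in $M_{m}$, is a
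mapping in $\mathcal E_{m}$. By Lemma \ref{universal} it has a normal u.c.p.
extension to $M^{(m)}$. The composition
\[
M_{0}\to M\to M^{(m)}\to M_{m}
\]
is the inclusion mapping, which is not semidiscrete. Hence the middle mapping is
not semidiscrete.

Since $\Gamma_{m}$ is residually finite, $L(\Gamma_{m})$ has a trace preserving
embedding in the ultrapower. In both examples we may use the trace preserving
conditional expectation.
\endproof

If an injective von Neumann algebra lay between $M$ and $M^{(m)}$, then the
inclusion would be semidiscrete by Connes' theorem. This proves Theorem
\ref{main}(c).

Playing the two halves of Theorem \ref{main} against each other, we find that
each additional factorization through $B(H)$ is a genuine restriction.

\begin{corollary}
\label{strict}
For every $m\geq1$ we have $\mathcal E_{m+1}\neq\mathcal E_{m}$.
\end{corollary}

\proof
Suppose that the classes are equal, and let $M$ be any von Neumann algebra. The
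inclusion $M^{(j)}\subseteq M^{(j+m)}$ is then in $\mathcal E_{m+1}$. By Lemma
\ref{universal} there is a normal u.c.p. mapping
\[
\psi_{j}:M^{(j+m+1)}\to M^{(j+m)}
\]
which fixes $M^{(j)}$. The mappings
$\Psi_{j}=\psi_{0}\circ\cdots\circ\psi_{j-1}:M^{(j+m)}\to M^{(m)}$ satisfy
$\Psi_{j+1}=\Psi_{j}$ on $M^{(j)}$. Thus they determine a u.c.p. mapping $\Psi$
from the inductive limit $A$ into $M^{(m)}$, which fixes $M$ and is normal on
each $M^{(j)}$. By (\ref{normalpart}) we have $\tilde\Psi(z_{j})=1$ for all $j$,
and hence $\tilde\Psi(z_{\omega})=1$. Therefore the inclusion
$M\subseteq M^{(m)}$ factors by normal u.c.p. mappings through $M^{(\omega)}$.
It is then semidiscrete, by Theorem \ref{main}(a) and Connes' theorem. For
$M=L(\Gamma_{m})$ this contradicts Corollary \ref{factor}.
\endproof

\section{Examples}
\label{examples}

\noindent{\bf 7.1.} The groups $\Gamma_{m}$ are not exact. Indeed if the
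$C^{*}$-algebra $C$ generated by the $\rho_{\sigma}$ were exact, then its
inclusion in $B(\ell^{2}\Gamma_{m})$ would be a point-norm limit of completely
positive contractive factorizations through matrix algebras (see \cite{BO},
\S 3.9). We could extend the first mapping in each factorization from $C$ to
$M_{0}$, and follow the second by the u.c.p. mapping
$B(\ell^{2}\Gamma_{m})\to M_{1}\subseteq M_{m}$ of Lemma \ref{steps}. This
contradicts Theorem \ref{notsemi}. In particular $\Gamma_{1}$ is a non-exact
group, generated by nine involutions, which is residually a finite $2$-group.

\vspace{5 mm}

\noindent{\bf 7.2.} Each of the $\Gamma_{m}$-spaces $(\Omega,\nu_{i})$ admits an
equivariant u.c.p. mapping
$\ell^{\infty}(\Gamma_{m})\to L^{\infty}(\Omega,\nu_{i})$. Nevertheless the
diagonal action on the product of all $m$ spaces is not amenable in the sense of
Zimmer, since the crossed product $M_{m}$ is not injective.

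\vspace{5 mm}

\noindent{\bf 7.3.} Let us define the \emph{order} of a von Neumann algebra $M$
to be the least $m\leq\omega$ for which $M\subseteq M^{(m)}$ is semidiscrete. It
exists by Theorem \ref{main}(a). The algebras of order $0$ are the injective
ones. By Lemma \ref{universal} and \cite{DP}, Theorem 5.8, the algebras of order
at most $1$ are the weakly exact ones. We have shown that $L(\Gamma_{m})$ has
order greater than $m$, and that the order $\omega$ occurs. We have not
determined the exact order of $L(\Gamma_{m})$. Although Corollary \ref{strict}
shows that the hierarchy of mappings is strict, we do not know whether every
finite order is attained by an algebra.

\end{document}
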